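\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\defi}[1]{\emph{\textbf{#1}}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HOM}{\mathbf{Hom}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Quot}{\mathrm{Quot}}

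\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{RQ}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\title{Donaldson--Thomas Moduli Spaces without\\ Lagrangian Fibrations or Global Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Moduli spaces of sheaves on a Calabi--Yau threefold are locally critical loci. We show that this fails globally. On every projective Calabi--Yau threefold, the derived Hilbert scheme of $n\geq 5$ points has no Lagrangian fibration, and so is not a derived critical locus. On a very general quintic, the scheme $\Hilb^n$ is the critical locus of a holomorphic function on a complex manifold if and only if $n\leq 3$. Both non-existence results extend to all curve classes and all positive ranks. The obstructions are a two-loop characteristic class of $(-1)$-shifted symplectic stacks and a parity condition in $K$-theory.
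\end{abstract}

\tableofcontents

\section{Introduction}

Donaldson--Thomas theory started from the fact that holomorphic bundles on a Calabi--Yau threefold are the critical points of the holomorphic Chern--Simons functional (\cite{Th}). That functional lives on an infinite-dimensional space. In finite dimensions the following is known.

\begin{itemize}
\item The moduli spaces are $(-1)$-shifted symplectic (\cite{PTVV}), and they are locally derived critical loci (\cite{BBJ}, after \cite{Beh} and \cite{JS}). The perverse sheaf of \cite{BBDJS} is glued from these local charts.
\item On some non-compact threefolds a single chart is enough. The basic case is $\Hilb^n(\Cc^3)$ (see \cite{BBS}).
\item Grataloup showed in \cite{Gr} that a global derived critical locus carries a Lagrangian fibration over the source of its potential. Such fibrations are the polarizations used in shifted geometric quantization (\cite{Saf}).
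\item A global chart, or a Lagrangian fibration, provides a square root of the virtual canonical bundle (see \cite{Joyce} and \cite{Cal}). This is an obstruction in general, but it vanishes for sheaves on Calabi--Yau threefolds (\cite{NO}, \cite{JU}).
\end{itemize}

This leaves a basic question. Is a Donaldson--Thomas moduli space on a \emph{projective} Calabi--Yau threefold $Y$ the critical locus of one function in finitely many variables? If not, does it at least have a Lagrangian fibration? We know of no earlier case in which either was excluded. We answer both questions negatively.

\begin{itemize}
\item For \emph{every} $Y$ and every $n\geq 5$, the $(-1)$-shifted symplectic Hilbert scheme of $n$ points has no Lagrangian fibration over any derived Artin stack. The same holds for $n=4$ unless $Y$ is an \'etale quotient of an abelian threefold (Theorem \ref{Th_NoFibration}).
\item Suppose that the Hodge endomorphisms of $H^3(Y,\Qq)$ act on $H^{3,0}$ by real numbers, as they do for a very general quintic. Then the \emph{scheme} $\Hilb^n(Y)$, with no extra structure, is the critical locus of a holomorphic function on a complex manifold if and only if $n\leq 3$ (Theorem \ref{Th_NoPotential}).
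\end{itemize}

Both theorems are proved for moduli of stable sheaves of any positive rank. For ideal sheaves in a fixed curve class, they exclude all the non-empty moduli spaces except possibly the first five, respectively the first four (Example \ref{Ex_Curves}). The hypothesis of the second theorem fails for some threefolds, such as the Fermat quintic. For those we only prove the derived statement.

The first theorem uses a characteristic class $\theta$ of Hodge type $(6,9)$, obtained by contracting Atiyah classes along a graph with two loops. It is a shifted version of the Rozansky--Witten classes (\cite{RW}), in the form given to them in \cite{Kap}, \cite{Kon} and \cite{RoW}. We show that a Lagrangian fibration forces $\theta=0$. The argument combines the idea of Bott's vanishing theorem (\cite{Bott}) with Costello's observation that cotangent theories have no diagrams with more than one loop (\cite{Cos}). We then evaluate $\theta$ on families of sheaves, by expanding into ribbon graphs as for the $\mathfrak{gl}_n$ weight system (\cite{BN}), and find that the holomorphic volume form of $Y$ detects it.

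The second theorem uses the fact that the cotangent sheaf of a critical locus has a symmetric presentation. Obstructions to symmetric resolutions were studied in another context in \cite{EPW}. Here a symmetric presentation on $\Hilb^4(Y)$ produces a Hodge endomorphism of $H^3(Y,\Qq)$ whose eigenvalue on $H^{3,0}$ is an algebraic integer with real part $-17/2$.

Section \ref{Sec_Background} collects the facts we need on Lagrangian fibrations, Atiyah classes and moduli of sheaves. Section \ref{Sec_Obstructions} constructs the two obstructions. Section \ref{Sec_Examples} computes them on Donaldson--Thomas moduli spaces and proves the two theorems.

\paragraph{Notation:}
\begin{itemize}
\item We work over $\Cc$. Derived Artin stacks are locally of finite presentation. Operations on complexes are derived, and obvious pull-backs are omitted. We put $\ell:=\cO[-3]$.
\item $Y$ is a connected smooth projective threefold with a nowhere vanishing holomorphic $3$-form $\varpi$. We assume nothing about $H^1(Y,\cO_Y)$.
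\item For perfect complexes $A,B$ on $Z\times Y$ we put $\HOM_Z(A,B):=\pr_{Z*}(A^\vee\otimes B)$. The map $\Tr:\HOM_Z(A,A)\to\ell$ is the trace followed by $\int_Y\varpi\wedge-$. By Serre duality, $\Tr(xy)$ is a perfect pairing between $\HOM_Z(A,B)$ and $\HOM_Z(B,A)$.
\item For a morphism $p:Z\to Y$, the structure sheaf of its graph in $Z\times Y$ is denoted $\cO_p$.
\item $H^{a,b}(Z):=H^b(Z,\Omega^a_Z)$. The bundle $\Pp(V)$ parametrizes rank one quotients of $V$.
\end{itemize}

\section{Symplectic Geometry of Moduli of Sheaves}
\label{Sec_Background}

\subsection{Lagrangian Fibrations}

Let $(X,\omega)$ be a $(-1)$-shifted symplectic derived Artin stack and put $\fg_X:=\Tt_X[-1]$. The $2$-form underlying $\omega$ is a symmetric perfect pairing
\[ \beta:\fg_X\otimes\fg_X\to\ell. \]

\begin{Def}[see Section 2.3 in \cite{Gr}]
A \defi{Lagrangian fibration} on $X$ is a morphism $\pi:X\to B$ to a derived Artin stack, together with a null-homotopy of $\omega$ as a closed $2$-form relative to $B$, such that the induced map $\Tt_{X/B}\to\pi^*\Ll_B[-1]$ is an equivalence.
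\end{Def}

\begin{Ex}[Theorem 3.5 in \cite{Gr}]
\label{Ex_Grataloup}
Let $N\to B$ be a Lagrangian fibration on a $0$-shifted symplectic stack, and let $L_1,L_2\to N$ be Lagrangian morphisms such that both maps $L_i\to B$ are equivalences. Then $L_1\times_NL_2\to B$ is a Lagrangian fibration. Taking $N=T^*B$ gives Lagrangian fibrations on the derived critical locus of a function on $B$ and on the derived zero locus of a closed $1$-form on $B$. The base $B$ may be singular, derived or stacky.
\end{Ex}

\subsection{Atiyah Classes}

A perfect complex $A$ on a derived Artin stack $X$ has an Atiyah class $\at_A:A\to A\otimes\Ll_X[1]$. We use the following standard properties (see Appendix A of \cite{STV}, and \cite{Hen}).

\begin{itemize}
\item[(A1)] $\at$ is a natural transformation of exact $\infty$-functors, and it is a derivation for the tensor product.
\item[(A2)] For $g:X'\to X$, the class $\at_{g^*A}$ is $g^*\at_A$ followed by $g^*\Ll_X\to\Ll_{X'}$.
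\item[(A3)] For $E$ on $X\times Y$, let $\alpha_E$ be the component of $\at_E$ along $\Ll_X$. Then the Atiyah class of $\pr_{X*}E$ is $\pr_{X*}\alpha_E$. This expresses that $\pr_{X*}$ commutes with infinitesimal base change.
\end{itemize}

By (A1) and (A3), the Atiyah class of $\HOM_X(E',E)$ is
\begin{equation}
\label{Eq_AtiyahHom}
y\longmapsto \alpha_E\,y-y\,\alpha_{E'}.
\end{equation}
Dually, $\at_A$ is a map $\fg_X\otimes A\to A$, which we call the \defi{action} of $\fg_X$ on $A$. The action of $\fg_X$ on itself is the \def{}{}\defi{bracket} $b$, and we define the \defi{cubic form}
\[ c:=\beta\circ(b\otimes 1):\fg_X^{\otimes 3}\to\ell. \]

\subsection{Moduli of Sheaves}

Let $F$ be a slope stable torsion-free sheaf of positive rank on $Y$. We write $\cM_n(F)$ for the derived stack of slope stable sheaves $E$ with $\ch(E)=\ch(F)-n[\mathrm{pt}]$, equipped with an isomorphism $\det E\simeq\det F$. Its classical truncation is a gerbe, banded by a finite group, over the usual moduli scheme $M_n(F)$. Subsheaves of finite colength in $F$ are slope stable, so taking kernels gives a morphism
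\[ \Quot(F,n)\to\cM_n(F) \]
from the projective scheme of length $n$ quotients of $F$. For $F=\cO_Y$ we have $M_n(F)=\Hilb^n(Y)$, and $\cM_n(F)$ is the derived structure used in Donaldson--Thomas theory (\cite{Th}, \cite{MNOP}).

Let $\cE$ be the universal sheaf on $\cM:=\cM_n(F)$. The complex $\HOM_\cM(\cE,\cE)$ is the orthogonal direct sum of its traceless part and of the central summand $R\Gamma(Y,\cO_Y)\otimes\cO$. By \cite{STV} (Section 3 and Appendix A), the class $\alpha_\cE$ identifies $\fg_\cM$ with the traceless part. By \cite{PTVV} (Sections 2.1 and 2.3), $\cM$ is $(-1)$-shifted symplectic, with $\beta(x,y)=\Tr(xy)$ up to a non-zero constant. Formula \eqref{Eq_AtiyahHom} shows that the bracket is the commutator. Up to non-zero constants, which will play no role, we therefore have
\begin{equation}
\label{Eq_ModuliDatum}
\beta(x,y)=\Tr(xy),\qquad c(x,y,z)=\Tr([x,y]z).
\end{equation}

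We will discard error terms with the following lemma.

\begin{Lem}
\label{Lem_Support}
Let $Z$ be smooth and projective, let $p:Z\to Y$ be a morphism, and let $D\subset Z$ be closed with $p(D)\neq Y$. If $W\in K_0(Z)$ is a combination of sheaves supported on $D$, then $\ch(W)\wedge p^*\varpi$ and $\ch(W)\wedge p^*\bar\varpi$ vanish in cohomology.
\end{Lem}

\begin{proof}
The class $W$ is a combination of classes $i_*\cO$, where $i:D'\to Z$ is a resolution of a subvariety of $D$. The image of $p\circ i$ has dimension at most $2$, so $i^*p^*\varpi=0$. We conclude by Grothendieck--Riemann--Roch and the projection formula.
\end{proof}

\section{Two Obstructions}
\label{Sec_Obstructions}

In Subsections \ref{Sec_Theta} and \ref{Sec_Vanishing} we define the class $\theta$ and show that it obstructs Lagrangian fibrations. Subsection \ref{Sec_Families} gives rules for computing it. The $K$-theoretic obstruction of Subsection \ref{Sec_KTheory} is independent of these.

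\subsection{The Theta Class}
\label{Sec_Theta}

Let $Z$ be a smooth projective variety. Then $\Omega^\bullet:=\bigoplus_k\Omega^k_Z[k]$ is a commutative algebra in the derived category of $Z$. Let $\cC_Z$ be the symmetric monoidal category whose objects are the perfect complexes and whose morphisms $A\to B$ are the maps $A\to B\otimes\Omega^\bullet$ in the derived category. Composition uses the wedge product. In $\cC_Z$, the Atiyah class is an endomorphism of $A$. Formulas written with elements are shorthand for morphisms in this category, and the Koszul signs are left to its symmetry.

\begin{Def}
A \defi{cubic datum} on $Z$ is a perfect complex $\fg$ with a symmetric perfect pairing $\beta:\fg\otimes\fg\to\ell$ and a map $c:\fg^{\otimes3}\to\ell$, both in the derived category of $Z$.
\end{Def}

Let $\gamma:\ell\to\fg\otimes\fg$ be the copairing inverse to $\beta$. For morphisms $\mu,\nu:\fg^{\otimes3}\to\ell$ in $\cC_Z$, we define $\langle\mu,\nu\rangle$ to be the composition
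\[ \ell^{\otimes3}\xrightarrow{\ \gamma^{\otimes3}\ }(\fg\otimes\fg)^{\otimes3}\simeq\fg^{\otimes3}\otimes\fg^{\otimes3}\xrightarrow{\ \mu\otimes\nu\ }\ell^{\otimes2}. \]
Here the $i$-th copy of $\gamma$ joins the $i$-th argument of $\mu$ to the $i$-th argument of $\nu$. The result is an element of $\bigoplus_kH^{k,k+3}(Z)$.

\begin{Lem}
\label{Lem_Signs}
We have $\langle\mu,\nu\rangle=\langle\nu,\mu\rangle$, and $\langle\mu\circ\sigma,\nu\circ\sigma\rangle=\mathrm{sgn}(\sigma)\langle\mu,\nu\rangle$ for every permutation $\sigma$ of the three arguments.
\end{Lem}

\begin{proof}
The swap of $\ell\otimes\ell$ is $-1$. So $\sigma$ acts on $\ell^{\otimes3}$ by its sign, which gives the second identity. Under $\fg\simeq\fg^\vee\otimes\ell$, the map $\gamma$ is the dual of $\beta$ tensored with $\ell\otimes\ell$. Since $\beta$ is symmetric, $\gamma$ is antisymmetric. Exchanging $\mu$ and $\nu$ therefore produces three signs from $\gamma^{\otimes3}$ and one from $\ell^{\otimes2}$.
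\end{proof}

Throughout the paper we use the antisymmetric polynomial
\[ P(x,y,z):=xyz(x-y)(y-z)(z-x). \]

\begin{Def}[Theta Class]
Let $a_i$ be the endomorphism of $\fg^{\otimes3}$ given by $\at_\fg$ on the $i$-th factor. The \defi{theta class} of a cubic datum is
\[ \theta:=\langle\, c\circ P(a_1,a_2,a_3),\ c\,\rangle\in H^{6,9}(Z). \]
If $X$ is $(-1)$-shifted symplectic and $g:Z\to X$ is a morphism, we write $\theta(g)$ for the theta class of $g^*(\fg_X,\beta,c)$.
\end{Def}

\subsection{Lagrangian Fibrations Kill the Theta Class}
\label{Sec_Vanishing}

\begin{Th}
\label{Th_Vanishing}
If a $(-1)$-shifted symplectic derived Artin stack $X$ has a Lagrangian fibration, then $\theta(g)=0$ for every morphism $g:Z\to X$ from a smooth projective variety.
\end{Th}

\begin{proof}
Let $\pi:X\to B$ be the fibration and write $\fg=\fg_X$. There is a fiber sequence
\[ \fa:=\Tt_{X/B}[-1]\longrightarrow\fg\longrightarrow\fq:=\pi^*\Tt_B[-1], \]
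and $\fa\simeq\fq^\vee\otimes\ell$ by non-degeneracy. We work in the symmetric monoidal $\infty$-category of perfect complexes with a finite decreasing filtration. We filter $\fg$ by $F^0=\fg$, $F^1=\fa$ and $F^2=0$. We write $\ell\langle k\rangle$ for $\ell$ with $F^k=\ell$ and $F^{k+1}=0$.

The Lagrangian fibration gives a null-homotopy of $\beta$ on $F^2(\fg\otimes\fg)=\fa\otimes\fa$. So $\beta$ lifts to a filtered map $\fg\otimes\fg\to\ell\langle1\rangle$. The adjoint map $\fg\to\fg^\vee\otimes\ell\langle1\rangle$ is an equivalence on $F^0$ because $\omega$ is symplectic, and on $F^1$ because $\fa\simeq\fq^\vee\otimes\ell$. Hence $\gamma$ lifts to a filtered map
\[ \ell\langle1\rangle\to\fg\otimes\fg. \]

We claim that the bracket also lifts to a filtered map. Let $N$ be the filtered complex $\fg^\vee\otimes\fg$. By (A1), applied to $\fa\to\fg$, the action of $\fg$ on itself lifts to a map $\fg\to F^0N$. The composition of this map with
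\[ F^0N\to\mathrm{gr}^0N=(\fa^\vee\otimes\fa)\oplus(\fq^\vee\otimes\fq) \]
is given by the actions of $\fg$ on $\fa$ and on $\fq$. Both $\fq$ and $\fa\simeq\fq^\vee\otimes\ell$ are pulled back from $B$. By (A2), both actions factor through $\fg\to\fq$, so they are null on $\fa$. A choice of null-homotopy lifts $\fa\to F^0N$ to $F^1N$. This is exactly a filtered map $\fg\to N$, and the claim follows. Thus $c$ lifts to a filtered map
\[ \fg^{\otimes3}\to\ell\langle1\rangle. \]

We now pull back to $Z$. By (A1), the Atiyah class of $g^*\fg$ is a filtered map, where $\Omega^1_Z$ is placed in filtration degree $0$. So $\theta(g)$ underlies a filtered map
\[ \ell^{\otimes3}\langle3\rangle\longrightarrow\ell^{\otimes2}\langle2\rangle\otimes\Omega^6_Z[6]. \]
The source is equal to its $F^3$, and $F^3$ of the target is zero. Therefore $\theta(g)=0$.
\end{proof}

\begin{RQ}
The proof does not use that $\omega$ is closed, and it uses $B$ only to know that $\fa$ acts trivially on $\fq$. It applies to any Lagrangian subcomplex $\fa\to\fg_X$ with this property. For a foliation, this is the property that the Bott connection provides.
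\end{RQ}

\subsection{The Theta Class of a Family of Sheaves}
\label{Sec_Families}

Let $E$ be a perfect complex on $Z\times Y$. The formulas \eqref{Eq_ModuliDatum} define a cubic datum on $\fg=\HOM_Z(E,E)$, and we denote its theta class by $\theta(E)$. If $E$ is the family classified by $g:Z\to\cM_n(F)$, then $\theta(g)=\theta(E)$, because $c$ vanishes on the orthogonal summand $R\Gamma(Y,\cO_Y)\otimes\cO$.

We will express $\theta(E)$ through a trilinear operation. Let $E_1,E_2,E_3$ be perfect complexes on $Z\times Y$. Put $\fg_{ij}:=\HOM_Z(E_j,E_i)$ and $\alpha_i:=\alpha_{E_i}$.

\begin{Def}
For a monomial $Q=t_1^it_2^jt_3^k$ of degree $d$, the class $T(E_1,E_2,E_3;Q)\in H^{d,d+3}(Z)$ is the composition
\[ \ell^{\otimes3}\to(\fg_{12}\otimes\fg_{21})\otimes(\fg_{23}\otimes\fg_{32})\otimes(\fg_{31}\otimes\fg_{13})\to\ell^{\otimes2}. \]
The first map is the product of the three copairings, and the second one is
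\[ (x,x',y,y',z,z')\longmapsto\Tr(\alpha_1^i\,x\,\alpha_2^j\,y\,\alpha_3^k\,z)\otimes\Tr(y'x'z'). \]
We extend the definition linearly to all polynomials $Q(t_1,t_2,t_3)$.
\end{Def}

By (A2), $T$ commutes with pull-back in $Z$. We put
\[ R(t_1,t_2,t_3):=P(t_1-t_2,\ t_2-t_3,\ t_3-t_1). \]
This polynomial is antisymmetric, and expanding it gives
\begin{equation}
\label{Eq_R}
R(t_1,t_2,0)=2t_1^5t_2-5t_1^4t_2^2+5t_1^2t_2^4-2t_1t_2^5.
\end{equation}

\begin{Prop}
\label{Prop_Rules}
\
\begin{enumerate}
\item $\theta(E)=-2\,T(E,E,E;R)$.
\item $T$ is antisymmetric under simultaneous permutations of the $E_i$ and of the $t_i$.
\item $T(E_1,E_2,E_3;Q)$ depends only on the classes $[E_i]\in K_0(Z\times Y)$, and it is additive in each of them.
\item For $V\in K_0(Z)$ we have
\[ T(V\cdot E_1,E_2,E_3;Q)=\sum_{j\geq0}\ch_j(V)\wedge T(E_1,E_2,E_3;\partial_{t_1}^jQ). \]
\item For $p:Z\to Y$ we have $p^*\varpi\wedge T(\cO_p,E_2,E_3;t_1Q)=0$.
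\end{enumerate}
\end{Prop}

\begin{proof}
On $\fg=\HOM_Z(E,E)$ put $m(x,y,z):=\Tr(xyz)$. Let $s$ be the transposition of the first two arguments. The form $m$ is cyclically invariant, and $c=m-ms$. For a morphism $u:\cO\to\fg$ in $\cC_Z$, let $\lambda_u$ and $\rho_u$ be left and right multiplication by $u$. They are adjoint for $\beta$, so
\begin{equation}
\label{Eq_Slide}
(\lambda_u\otimes1)\gamma=(1\otimes\rho_u)\gamma,\qquad(\rho_u\otimes1)\gamma=(1\otimes\lambda_u)\gamma.
\end{equation}

(1) We write $P$ for $P(a_1,a_2,a_3)$. We have $msP=-mPs$ and $cs=-c$. By Lemma \ref{Lem_Signs}, $\langle msP,c\rangle=\langle mPs,cs\rangle=-\langle mP,c\rangle$. Therefore
\[ \theta(E)=2\langle mP,c\rangle=2\langle mP,m\rangle-2\langle mP,ms\rangle. \]
Let $\lambda_i$ and $\rho_i$ be left and right multiplication by $\alpha_E$ on the $i$-th factor of $\fg^{\otimes3}$, with indices modulo $3$. These six operators commute. We have $a_i=\lambda_i-\rho_i$ by \eqref{Eq_AtiyahHom}, and $m\rho_i=m\lambda_{i+1}$. Hence $mP=mR(\lambda_1,\lambda_2,\lambda_3)$, and so $\langle mP,ms\rangle=T(E,E,E;R)$.

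It remains to see that $\langle mP,m\rangle=0$. For any polynomial $H$ in the six operators, \eqref{Eq_Slide} gives
\[ \langle mH\lambda_2,m\rangle=\langle mH\rho_1,m\rangle=\langle mH,m\lambda_1\rangle=\langle mH,m\rho_3\rangle=\langle mH\lambda_3,m\rangle. \]
This is enough, because $t_2-t_3$ divides $R$.

(2) Put $\Theta(u_1,u_2,u_3):=\langle m(\lambda_{u_1}\otimes\lambda_{u_2}\otimes\lambda_{u_3}),ms\rangle$. It is cyclically invariant by Lemma \ref{Lem_Signs}. The same lemma and \eqref{Eq_Slide} give
\begin{align*}
\Theta(u_1,u_2,u_3)&=-\langle m,\ ms(\lambda_{u_2}\otimes\lambda_{u_1}\otimes\lambda_{u_3})\rangle\\
&=-\langle m(\rho_{u_2}\otimes\rho_{u_1}\otimes\rho_{u_3}),\ ms\rangle=-\Theta(u_3,u_2,u_1).
\end{align*}
Now take $E=E_1\oplus E_2\oplus E_3$, with projectors $e_1,e_2,e_3$. Then $T(E_1,E_2,E_3;t_1^it_2^jt_3^k)$ is equal to $\Theta(e_1\alpha_E^i,e_2\alpha_E^j,e_3\alpha_E^k)$.

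(3) Additivity for direct sums is clear. Let $E'\to E_1\to E''$ be a triangle with boundary map $\delta$, and let $\sigma$ be a non-zero section of $\cO_{\Pp^1}(1)$. On $Z\times\Pp^1\times Y$, take the fiber of $\delta\otimes\sigma:E''\to E'(1)[1]$. It restricts to $E'\oplus E''$ over the zero of $\sigma$, and to $E_1$ over the other points of $\Pp^1$. A cohomology class on $Z\times\Pp^1$ has the same restriction to all the fibers, so $T$ takes the same value on $E_1$ and on $E'\oplus E''$.

(4) By (3) and the splitting principle, we may assume that $V$ is a line bundle. Replacing $E_1$ by $V\otimes E_1$ twists $\fg_{12},\fg_{13}$ by $V$ and $\fg_{21},\fg_{31}$ by $V^{-1}$. These twists cancel in the contraction. The class $\alpha_1$ becomes $\alpha_1+c_1(V)$, and the statement is Taylor's formula.

(5) The sheaf $\cO_p$ is pulled back from the diagonal of $Y\times Y$. By (A2), $\alpha_{\cO_p}$ factors through $p^*\Omega^1_Y\to\Omega^1_Z$. Wedging with $p^*\varpi$ kills this map of sheaves.
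\end{proof}

The next lemma is where the volume form enters. It says that integrating over the position of a point turns the two-loop contraction into an ordinary trace.

\begin{Lem}
\label{Lem_Point}
Let $S$ be smooth and projective, and let $p:Y\times S\to Y$ and $r:Y\times S\to S$ be the projections. Let $E_2,E_3$ be families of perfect complexes on $Y$ parametrized by $S$. Then
\[ r_*\big(p^*\varpi\wedge T(\cO_p,E_2,E_3;t_2^jt_3^k)\big)=\pm\,\tr(\varphi)\in H^{j+k,j+k}(S), \]
where $\varphi$ is the endomorphism $y\mapsto\alpha_2^j\,y\,\alpha_3^k$ of $\HOM_S(E_3,E_2)$ in $\cC_S$.
\end{Lem}

\begin{proof}
We take $Z=Y\times S$ and $E_1=\cO_p$. Restricting to the graph of $p$, we view $E_2$ and $E_3$ as complexes on $Z$, and we put $\cH:=E_2\otimes E_3^\vee$. Then
\[ \fg_{12}=E_2^\vee,\qquad\fg_{13}=E_3^\vee,\qquad\fg_{23}=r^*r_*\cH,\qquad\fg_{32}=r^*r_*\cH^\vee. \]
The compositions $\fg_{12}\otimes\fg_{23}\to\fg_{13}$ and $\fg_{13}\otimes\fg_{32}\to\fg_{12}$ are induced by the counits $r^*r_*\cH\to\cH$ and $r^*r_*\cH^\vee\to\cH^\vee$.

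The two trilinear forms in the definition of $T$ are $\beta(x\varphi(y),z)$ and $\beta(z'y',x')$. We cancel these two pairings against the copairings in $(z,z')$ and $(x,x')$. The first cancellation substitutes $x\varphi(y)$ for $z'$. The second one takes the trace of the endomorphism $x\mapsto x\varphi(y)y'$ of $E_2^\vee$. Up to sign, $T$ is therefore the composition
\[ \ell\xrightarrow{\ (\varphi\otimes1)\gamma\ }r^*r_*\cH\otimes r^*r_*\cH^\vee\longrightarrow\cH\otimes\cH^\vee\longrightarrow\cO_Z. \]
By adjunction, it corresponds on $S$ to $(\varphi\otimes1)\gamma$ followed by the cup product $r_*\cH\otimes r_*\cH^\vee\to r_*\cO_Z$. The operation $r_*(p^*\varpi\wedge-)$ composes this with $\int_Y\varpi\wedge-:r_*\cO_Z\to\ell$, which turns the cup product into the Serre pairing $\beta$. We obtain $\beta(\varphi\otimes1)\gamma=\pm\tr(\varphi)$.
\end{proof}

\subsection{Global Potentials and $K$-Theory}
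\label{Sec_KTheory}

Recall from \cite{Beh} that a $1$-form $\eta$ is \defi{almost closed} if $d\eta$ has coefficients in the ideal of the zero scheme of $\eta$. Exact forms $df$ are examples.

\begin{Prop}
\label{Prop_Splitting}
Suppose that some analytic open neighbourhood of the image of $\Quot(F,n)$ in $M_n(F)$ is isomorphic, as a complex space, to the zero scheme of an almost closed holomorphic $1$-form on a complex manifold $U$. Then there is a vector bundle $W$ on $\Quot(F,n)$ such that, for every smooth quasi-projective variety $Z$ over $\Quot(F,n)$,
\[ [\HOM_Z(\cE,\cE)]=[W^\vee]-[W]\quad\text{in }K_0(Z). \]
\end{Prop}

\begin{proof}
On the zero scheme, the derivative of the $1$-form is a symmetric map $T_U\to T_U^\vee$. Its cokernel is the sheaf of K\"ahler differentials. We pull this presentation back to the projective scheme $\Quot(F,n)$, where it is algebraic by GAGA, and call it $h:W\to W^\vee$.

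Let $\cA$ be the underived pull-back to $Z$ of $\Omega^1_{M_n(F)}$, and let $\cA^*$ be its underived dual. On $Z$, the cokernel of $h$ is $\cA$. Since $h$ is symmetric, its kernel is $\cA^*$. Hence $[W^\vee]-[W]=[\cA]-[\cA^*]$.

The pull-back $\Ll$ of $\Ll_{\cM_n(F)}$ to $Z$ satisfies $\Ll\simeq\Ll^\vee[1]$. It has amplitude $[-1,0]$ and $H^0(\Ll)=\cA$. So $H^{-1}(\Ll)=H^0(\Ll^\vee)=\cA^*$, and $[\Ll]=[\cA]-[\cA^*]$ as well. Finally, $\Ll[-2]$ is the traceless part of $\HOM_Z(\cE,\cE)$, and $\chi(\cO_Y)=0$.
\end{proof}

No compatibility between the $1$-form and the derived or symplectic structure is assumed here. We will test the conclusion with the following invariant.

\begin{Def}
For $w\in K_0(Y\times Y)$, the number $\epsilon(w)\in\Cc$ is defined by
\[ \int_{Y\times Y}\ch_3(w)\wedge\pr_1^*\varpi\wedge\pr_2^*\bar\varpi=\epsilon(w)\int_Y\varpi\wedge\bar\varpi. \]
It is the eigenvalue on $H^{3,0}$ of the Hodge endomorphism of $H^3(Y,\Qq)$ given by the correspondence $\ch_3(w)$.
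\end{Def}

\begin{Lem}
\label{Lem_Epsilon}
Let $\tau$ exchange the factors of $Y\times Y$, and let $\Delta$ be the diagonal.
\begin{enumerate}
\item $\epsilon(w^\vee)=-\epsilon(w)$, $\ \epsilon(\tau^*w)=\overline{\epsilon(w)}$, and $\epsilon([\cO_\Delta]\cdot w)=\mathrm{rk}(w)$.
\item $\epsilon(w)$ is an algebraic integer.
\item For every dense Zariski open $Y^\circ\subset Y$, the map $\epsilon$ factors through the surjection $K_0(Y\times Y)\to K_0(Y^\circ\times Y^\circ)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) follows from the definition, since $\ch_3(w)$ is real and $\int_Y\varpi\wedge\bar\varpi$ is purely imaginary. (3) follows from Lemma \ref{Lem_Support}, applied to the two projections.

For (2), consider the endomorphism $x\mapsto\pr_{2!}(w\cdot\pr_1^*x)$ of the finitely generated group $K^1_{\mathrm{top}}(Y)$. By Riemann--Roch (\cite{AH}), its complexification is the endomorphism
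\[ x\longmapsto\pr_{2*}\big(\ch(w)\wedge\pr_1^*(x\wedge\mathrm{td}_Y)\big) \]
of $H^{\mathrm{odd}}(Y,\Cc)$. This map preserves $\bigoplus_jH^{j+3,j}(Y)=\Cc\varpi$ and acts there by $\epsilon(w)$. So $\epsilon(w)$ is an eigenvalue of an integer matrix.
\end{proof}

\begin{Def}
We say that $Y$ is \defi{of real type} if every endomorphism of the Hodge structure $H^3(Y,\Qq)$ acts on $H^{3,0}$ by a real number.
\end{Def}

\begin{Ex}
\label{Ex_RealType}
Take a smooth projective family of Calabi--Yau threefolds over a connected manifold, and assume that its Yukawa coupling is not identically zero. Then the very general member is of real type. Indeed, a Hodge endomorphism $e$ of a very general member remains a Hodge endomorphism under parallel transport to the nearby members. Its eigenvalue $\mu$ on $H^{3,0}$ is constant, being a root of a fixed polynomial. Differentiating $e\varpi=\mu\varpi$ shows that $e$ acts by $\mu$ on all the third derivatives of $\varpi$. At some nearby point, one of these has a non-zero component in $H^{0,3}$, where $e$ acts by $\bar\mu$. So $\mu=\bar\mu$.

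This applies to quintics in $\Pp^4$. Their Yukawa coupling is the multiplication from degree $5$ to degree $15$ in the Jacobian ring (see Chapter 6 of \cite{Voi}), which is non-zero.
\end{Ex}

\section{Donaldson--Thomas Moduli Spaces}
\label{Sec_Examples}

\subsection{Non-Existence of Lagrangian Fibrations}

We test $\theta$ on families of quotients made of two clusters. One has length two and moves over the whole of $Y$. The other stays over a proper subvariety.

\begin{Prop}
\label{Prop_Formula}
Let $S$ be a smooth projective fourfold and let $q:S\to Y$ be a morphism with $\dim q(S)\leq2$. Let $F\to G$ be a flat family over $S$ of quotients of length $n-2$, set-theoretically supported on the graph of $q$. Suppose that
\[ \int_S\ch_4\big(\HOM_S(F,G)\big)\neq0. \]
Then there are a smooth projective variety $Z$ and a morphism $g:Z\to\Quot(F,n)\to\cM_n(F)$ with $\theta(g)\neq0$.
\end{Prop}

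\begin{proof}
References (1)--(5) are to Proposition \ref{Prop_Rules}.

\emph{Step 1: the family.} Let $p:Z_1=\Pp(\Omega^1_Y)\to Y$ be the space of length two subschemes supported at one point. Let $L$ be its tautological line bundle and put $h=c_1(L)$. The universal subscheme has class
\[ G_1:=(1+L)[\cO_p]. \]
Choose a dense open $Y^\circ\subset Y$ which is disjoint from $q(S)$ and on which there is a surjection $F\to\cO$. Over $p^{-1}(Y^\circ)\times S$, the direct sum of the two quotients of $F$ defines a morphism to $\Quot(F,n)$. Let $\nu:Z\to Z_1\times S$ be a birational morphism, with $Z$ smooth and projective, on which this morphism extends. This defines $g$. We will show that $\int_Zp^*\varpi\wedge\theta(g)\neq0$. Note that $\dim Z=9$.

\emph{Step 2: the collisions do not contribute.} Let $\cG$ be the universal quotient on $Z\times Y$, and let $D\subset Z$ be the preimage of $Y\setminus Y^\circ$ under $p$. By flatness, $\cG$ is supported on the union of the graphs of $p$ and $q$. Away from $D$, its class in the Grothendieck group of this union is $\nu^*(G_1+[G])$. By localization and d\'evissage,
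\[ [\cG]=\nu^*(G_1+[G])+W_1[\cO_p]+W_2[\cO_q], \]
where $W_1,W_2\in K_0(Z)$ are supported on $D$. By (1)--(4) and Lemma \ref{Lem_Support}, the terms of $p^*\varpi\wedge\theta(g)$ which involve $W_1$ or $W_2$ vanish. With $E:=[F]-[G]$ we obtain
\[ \int_Zp^*\varpi\wedge\theta(g)=-2\int_{Z_1\times S}p^*\varpi\wedge T(E-G_1,E-G_1,E-G_1;R). \]

\emph{Step 3: expansion in $G_1$.} The term without $G_1$ is pulled back from $H^{6,9}(S)=0$. By (2) and (4), the terms with at least two copies of $G_1$ are sums of multiples of classes $T(\cO_p,\cO_p,E';t_1^it_2^jt_3^k)$. If $i>0$ or $j>0$, such a class is killed by $p^*\varpi$, by (5). If $i=j=0$, it is zero by (2). The three terms with exactly one copy of $G_1$ are equal, by (2).

Write $R=\sum_jt_1^jR_j(t_2,t_3)$. By (4) and (5),
\[ p^*\varpi\wedge T(G_1,E,E;R)=p^*\varpi\wedge\sum_jj!\,\ch_j(1+L)\wedge T(\cO_p,E,E;R_j). \]
The classes $T(\cO_p,E,E;R_j)$ are pulled back from $Y\times S$, and $j!\,\ch_j(1+L)=h^j$ for $j>0$. We integrate along the fibers $\Pp^2$ of $Z_1\to Y$. The terms with $j<2$ give zero. For $j>2$, the class $p_*h^j$ has type $(j-2,j-2)$ and is killed by $\varpi$. Therefore
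\begin{equation}
\label{Eq_Step3}
\int_Zp^*\varpi\wedge\theta(g)=6\int_{Y\times S}p^*\varpi\wedge T(\cO_p,E,E;R_2).
\end{equation}

\emph{Step 4: expansion in $G$.} The polynomial $R_2$ is antisymmetric and homogeneous of degree $4$, and $R_2(t_2,0)=5t_2^4$ by \eqref{Eq_R}. The family $F$ is constant, so $\alpha_F=0$. Using (2), we get
\[ T(\cO_p,E,E;R_2)=-10\,T(\cO_p,G,F;t_2^4)+T(\cO_p,G,G;R_2). \]

We claim that the last term does not contribute to \eqref{Eq_Step3}. By d\'evissage, $[G]=V\cdot[\cO_q]$ for some $V\in K_0(S)$. By (2), (4) and Lemma \ref{Lem_Point}, it is enough to show that every endomorphism $y\mapsto\alpha^jy\alpha^k$ of $\HOM_S(\cO_q,\cO_q)$ has trace zero. This trace is the pull-back along $(q,q)$ of the corresponding trace on $\HOM_{Y\times Y}(\cO_{\pr_2},\cO_{\pr_1})$, which lies in $H^{d,d}(Y\times Y)$ with $d=j+k$. If $d\geq3$, the pull-back vanishes because $\dim q(S)\leq2$. Suppose that $d\leq2$. The complex on $Y\times Y$ is supported on the diagonal, so the trace comes from the local cohomology group $H^d_\Delta(Y\times Y,\Omega^d)$. This group is zero because $\Delta$ has codimension $3$. The claim follows.

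By \eqref{Eq_AtiyahHom}, left multiplication by $\alpha_G$ is the Atiyah class of $\HOM_S(F,G)$. The trace of its fourth power is $4!\,\ch_4$. So Lemma \ref{Lem_Point} shows that \eqref{Eq_Step3} is a non-zero multiple of $\int_S\ch_4(\HOM_S(F,G))$.
\end{proof}

\begin{Th}
\label{Th_NoFibration}
Let $Y$ be any projective Calabi--Yau threefold, and let $F$ be a slope stable torsion-free sheaf of positive rank. Assume one of the following:
\begin{itemize}
\item $n\geq5$;
\item $n=4$, $F=\cO_Y$, and $Y$ is not an \'etale quotient of an abelian threefold.
\end{itemize}
Then no open substack of $\cM_n(F)$ containing the image of $\Quot(F,n)$ has a Lagrangian fibration. In particular, as a $(-1)$-shifted symplectic stack, $\cM_n(F)$ is not the derived critical locus of a function, nor the derived zero locus of a closed $1$-form, on any derived Artin stack.
\end{Th}

\begin{proof}
The last sentence follows from the previous one by Example \ref{Ex_Grataloup}. By Theorem \ref{Th_Vanishing}, it is enough to find $S$ and $G$ as in Proposition \ref{Prop_Formula}.

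In the first case, we replace $F$ by a subsheaf of colength $n-5$ and assume that $n=5$. Choose a point $y\in Y$ at which $F$ is locally free, with maximal ideal $\fm$, and a surjection $F\to\cO$ near $y$. The ideals $I\subset\fm$ of colength two supported at $y$ are parametrized by $\Pp^2=\Pp(\fm/\fm^2)$, with $L=\fm/I=\cO(1)$. Put $h=c_1(L)$. We have $\fm^2/\fm I\simeq L^2$ and $I/\fm^2=\ker(\fm/\fm^2\to L)$. So $I/\fm I$ is a vector bundle of rank $3$ on $\Pp^2$, with class $3-L+L^2$.

Let $S=\Pp(I/\fm I)$, with tautological quotient $L'$. The kernel of $I\to L'$ defines a flat family of length three subschemes supported at $y$. Let $G$ be its structure sheaf. Then $\HOM_S(F,G)$ has class $\mathrm{rk}(F)\cdot(1+L+L')$. We have $h^4=0$, and the Segre class formula gives
\[ \int_Sc_1(L')^4=\int_{\Pp^2}\frac{1-h}{1-2h}=2. \]
Hence $\int_S\ch_4(\HOM_S(F,G))\neq0$.

In the second case, let $H\subset Y$ be a smooth very ample surface. Take $S=\Pp(\Omega^1_Y|_H)$, with its family $G$ of length two subschemes. Then $\HOM_S(\cO_Y,G)$ has class $1+L$, and
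\[ \int_Sc_1(L)^4=(c_1(Y)^2-c_2(Y))\cdot H=-c_2(Y)\cdot H. \]
By Yau's theorem (\cite{Yau}), this number vanishes only if $Y$ is an \'etale quotient of an abelian threefold.
\end{proof}

\begin{RQ}
We do not claim that the bounds on $n$ in Theorem \ref{Th_NoFibration} are optimal. The class $\theta$ is built from the derived structure, so the theorem says nothing about the underlying scheme. The scheme is the subject of the next subsection.
\end{RQ}

\subsection{Non-Existence of Global Potentials}

We now use two clusters of length two, both moving over $Y$. This time the collisions matter, so we need an explicit family.

\begin{Lem}
\label{Lem_Family}
Let $Y^\circ\subset Y$ be a dense open subset. There are a smooth variety $Z$, a projective morphism $f=(p,q):Z\to Y^\circ\times Y^\circ$, a flat family $\xi\subset Z\times Y^\circ$ of subschemes of length four, an involution $\tau$ of $Z$ which covers the exchange of $p$ and $q$ and preserves $\xi$, and a line bundle $u$ on $Z$, with the following properties.
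\begin{enumerate}
\item $u\otimes\tau^*u\simeq K_Z$.
\item $[\cO_\xi]=V_1[\cO_p]+V_2[\cO_q]$ in $K_0(Z\times Y)$, for some $V_1,V_2\in K_0(Z)$.
\item The fibers of $f$ away from the diagonal are $\Pp^2\times\Pp^2$. On them $V_1=1+\cO(1,0)$, $V_2=1+\cO(0,1)$ and $u=\cO(0,-3)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\Sigma$ be the blow-up of $Y^\circ\times Y^\circ$ along the diagonal, with exceptional divisor $D$. Then $K_\Sigma=\cO(2D)$. It carries a flat family $\zeta$ of length two subschemes, with an exact sequence
\[ 0\to\cO_\zeta\to\cO_p\oplus\cO_q\to\cO_p|_D\to0. \]
Near a point of $D$ we can choose analytic coordinates $(x,y_1,y_2)$ on $Y$, depending on the point of $\Sigma$, such that
\[ I_\zeta=\big(y_1,\ y_2,\ (x-x(p))(x-x(q))\big),\qquad D=\{x(p)=x(q)\}. \]
So $\cN:=I_\zeta/I_\zeta^2$ is locally free of rank $3$ on $\zeta$. Its restrictions to the graphs of $p$ and $q$ are vector bundles $\cN_1$ and $\cN_2$ on $\Sigma$, which agree on $D$. In these coordinates, the determinant of the natural map $\cN_1\to p^*\Omega^1_Y$ is $\pm(x(p)-x(q))$, and this map is an isomorphism away from $D$. Hence $\det\cN_1\simeq\cO(-D)$, and likewise for $\cN_2$.

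Let $\Pi:=\Pp(\cN_1)\times_\Sigma\Pp(\cN_2)$, with tautological quotients $L_1$ and $L_2$. Then
\[ K_\Pi=K_\Sigma\otimes L_1^{-3}\det\cN_1\otimes L_2^{-3}\det\cN_2=L_1^{-3}L_2^{-3}. \]
Consider the map $\psi:\pr_*\cN\to\cN_1\oplus\cN_2\to L_1\oplus L_2$ on $\Pi$. The cokernel of the first arrow is $\cN_1|_D$. So the cokernel of $\psi$ is that of the diagonal map $\cN_1|_D\to(L_1\oplus L_2)|_D$. This is $L_1|_\Xi$, where $\Xi$ is the diagonal of $\Pp(\cN_1|_D)\times_D\Pp(\cN_2|_D)$. The subvariety $\Xi$ is smooth of codimension $3$ in $\Pi$.

Let $Z$ be the blow-up of $\Pi$ along $\Xi$, with exceptional divisor $D'$. On $Z$, the cokernel of $\psi$ is $L_1|_{D'}$, so the image of $\psi$ is locally free of rank two. Thus the image of
\[ I_\zeta\to(L_1\otimes\cO_p)\oplus(L_2\otimes\cO_q) \]
is flat over $Z$, of length two. The kernel of this map is the ideal of a flat family $\xi$ of length four. The construction is symmetric in $p$ and $q$, which gives $\tau$. The exact sequences above give property 2, with
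\[ V_1=1+L_1-[\cO_D]-L_1[\cO_{D'}],\qquad V_2=1+L_2. \]
Finally $K_Z=L_1^{-3}L_2^{-3}(2D')$, so $u:=L_2^{-3}(D')$ satisfies properties 1 and 3.
\end{proof}

\begin{Prop}
\label{Prop_Seventeen}
Assume that the tangent bundle of $Y^\circ$ is trivial, and let $Z$ be as in Lemma \ref{Lem_Family}. Suppose that
\[ [\HOM_Z(\cO_\xi,\cO_\xi)]=w-w^\vee \]
for some $w\in K_0(Z)$ with $\tau^*w=w$. Then $\mu:=\epsilon(f_*(wu))$ satisfies $\mu+\bar\mu=-17$.
\end{Prop}

\begin{proof}
We multiply both sides by $u$, push forward along $f$ and apply $\epsilon$. This makes sense by Lemma \ref{Lem_Epsilon}.

The morphism $f$ has relative dimension $4$, and its target has trivial canonical bundle. Grothendieck duality and the relation $u^{-1}K_Z=\tau^*u$ give
\[ \big(f_*(w^\vee u)\big)^\vee=f_*(w\cdot\tau^*u)=\tau^*f_*(wu). \]
By Lemma \ref{Lem_Epsilon}, $\epsilon(f_*(w^\vee u))=-\bar\mu$. So the right-hand side gives $\mu+\bar\mu$.

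We turn to the left-hand side. We have $[\HOM_Z(\cO_p,\cO_p)]=\sum_i(-1)^i[\Lambda^ip^*T_Y]=0$, and likewise for $q$. We also have $\cO_p^\vee\simeq\cO_p[-3]$, so base change gives
\[ [\HOM_Z(\cO_p,\cO_q)]=[\HOM_Z(\cO_q,\cO_p)]=-f^*[\cO_\Delta]. \]
By the projection formula,
\[ f_*\big([\HOM_Z(\cO_\xi,\cO_\xi)]\cdot u\big)=-[\cO_\Delta]\cdot f_*\big((V_1^\vee V_2+V_1V_2^\vee)u\big). \]
By Lemma \ref{Lem_Epsilon}, the value of $\epsilon$ on this class is minus the rank of the last push-forward. That rank is an Euler characteristic on the general fiber $\Pp^2\times\Pp^2$. Writing $\chi_k=\chi(\Pp^2,\cO(k))$, it is
\[ (\chi_0+\chi_{-1})(\chi_{-3}+\chi_{-2})+(\chi_0+\chi_1)(\chi_{-3}+\chi_{-4})=1\cdot1+4\cdot4=17.\qedhere \]
\end{proof}

\begin{Th}
\label{Th_NoPotential}
Let $Y$ be a projective Calabi--Yau threefold of real type, for example a very general quintic. Let $F$ be a slope stable torsion-free sheaf of positive rank, and let $n\geq4$. Then no analytic open neighbourhood of the image of $\Quot(F,n)$ in $M_n(F)$ is isomorphic, as a complex space, to the zero scheme of an almost closed holomorphic $1$-form on a complex manifold.

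In particular, $\Hilb^n(Y)$ is the critical locus of a holomorphic function on a complex manifold if and only if $n\leq3$.
\end{Th}

\begin{proof}
We replace $F$ by a subsheaf of colength $n-4$ and assume that $n=4$. Suppose that such a neighbourhood exists, and let $W$ be the vector bundle of Proposition \ref{Prop_Splitting}.

Choose a dense open $Y^\circ$ on which the tangent bundle is trivial and on which there is a surjection $F\to\cO$. Let $Z$ be as in Lemma \ref{Lem_Family}. The quotient $F\to\cO_\xi$ defines a $\tau$-invariant morphism $Z\to\Quot(F,4)$, and on $Z\times Y$ we have $[\cE]=[F]-[\cO_\xi]$. Put $A:=[\HOM_Z(F,\cO_\xi)]$. Serre duality gives $[\HOM_Z(\cO_\xi,F)]=-A^\vee$ and $\chi(F,F)=0$. Hence
\[ [W^\vee]-[W]=[\HOM_Z(\cE,\cE)]=-A+A^\vee+[\HOM_Z(\cO_\xi,\cO_\xi)]. \]
The class $w:=[W^\vee]+A$ is $\tau$-invariant, so it satisfies the hypothesis of Proposition \ref{Prop_Seventeen}. We obtain $\mu+\bar\mu=-17$. Since $Y$ is of real type, $\mu=-17/2$. This is not an algebraic integer, which contradicts Lemma \ref{Lem_Epsilon}.

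For $n\leq3$ the scheme $\Hilb^n(Y)$ is smooth, so it is the critical locus of the zero function on itself. The very general quintic is of real type by Example \ref{Ex_RealType}.
\end{proof}

\begin{Ex}
\label{Ex_Curves}
Let $I_m(Y,d)$ be the Hilbert scheme of one-dimensional subschemes with class $d\in H_2(Y,\mathbb{Z})$ and holomorphic Euler characteristic $m$. These are the moduli spaces of \cite{MNOP}. Fix an effective class $d$, and let $m_0$ be the smallest $m$ for which $I_m(Y,d)$ is non-empty. We apply the two theorems to an ideal sheaf $F$ in $I_{m_0}(Y,d)$. For every $Y$ and every $m\geq m_0+5$, the $(-1)$-shifted symplectic enhancement of $I_m(Y,d)$ has no Lagrangian fibration. For $Y$ of real type and $m\geq m_0+4$, the scheme $I_m(Y,d)$ is not a critical locus.
\end{Ex}

\begin{RQ}
For an arbitrary $Y$, the proof of Theorem \ref{Th_NoPotential} shows that a global potential on $\Hilb^n(Y)$, for one $n\geq4$, forces the existence of a class $w\in K_0(Y\times Y)$ such that $\epsilon(w)+\overline{\epsilon(w)}$ is an odd integer. The Fermat quintic has such a class. It has automorphisms acting on $\varpi$ by a primitive fifth root of unity $\zeta_5$ and by $\zeta_5^2$, and $\zeta_5+\zeta_5^2$ has real part $-1/2$. Theorem \ref{Th_NoFibration} excludes, on such threefolds too, any regular potential that induces the Donaldson--Thomas derived symplectic structure. We leave open whether the underlying scheme can be the critical locus of some other function.
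\end{RQ}

\end{document}
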